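\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=false]{hyperref}
\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HC}{\mathcal C}
\newcommand{\U}{\mathfrak U}
\newcommand{\Cen}{\mathfrak Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
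\newcommand{\bX}{\mathbf X}
\newcommand{\disc}{\mathrm{disc}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\SL}{SL}

\title{A Paley--Wiener Theorem for the Harish-Chandra\\ Schwartz Space of a Real Spherical Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the Fourier image of the Harish-Chandra Schwartz space of every unimodular real spherical variety. The main step is to prove that the adjoints of Bernstein's maps preserve Schwartz spaces.
\end{abstract}

\section{Introduction}

Bernstein's second adjoint theorem can be read geometrically. Its counit is an equivariant map from functions on a boundary degeneration of a $p$-adic group to functions on the group, and it is the identity near infinity \cite{BK}. Sakellaridis and Venkatesh based the harmonic analysis of $p$-adic spherical varieties on maps of this kind \cite{SV}. Crisp and Higson \cite{CH} found that over $\R$ the natural home for the counit is Harish-Chandra's Schwartz space. They constructed it for $\SL(2,\R)$ from two facts: the reciprocal of the $c$-function multiplies the Schwartz space into itself, and wave packets are Schwartz functions. They also proposed to obtain it from a wave equation, and to rebuild Harish-Chandra's theory around it. In this paper we shall pursue that proposal for all real spherical spaces, as far as a description of the Schwartz space itself.

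Let $X$ be the set of real points of a homogeneous variety of a real reductive group $G$. Assume that $X$ has an invariant measure, and that a minimal parabolic subgroup has an open orbit. There is a finite family of boundary degenerations $X_J$, with $X_\emptyset=X$, and on each the action of $G$ commutes with that of a vector group $A_J$. There are \emph{Bernstein maps} $B_J\colon L^2(X_J)\to L^2(X)$, which play the role of the counit. Denote by $P_J$ the projection onto the part of $L^2(X_J)$ that is discrete modulo $A_J$, and by $\HC(X_J)_\disc$ the Schwartz functions in its range. Each isomorphism $w\colon \fa_J\to\fa_{J'}$ induced by the little Weyl group gives a unitary \emph{scattering operator} $S_w$ between discrete parts, with $B_{J'}S_w=B_J$.

\begin{theorem*}
The operators $B_J$, $B_J^*$, $P_J$ and $S_w$ are continuous maps between Harish-Chandra Schwartz spaces. The transform $f\mapsto (P_JB_J^*f)_J$ is an isomorphism of Fr\'echet $G$-modules
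\[
\HC(X)\stackrel{\cong}{\longrightarrow}
\Bigl\{\,(g_J)\in\bigoplus_J\HC(X_J)_\disc \;:\; S_wg_J=g_{J'}\ \text{for all } w\colon\fa_J\to\fa_{J'}\Bigr\}.
\]
\end{theorem*}

The precise formulation is in Section~\ref{sec-pw}. We do not assume that $X$ is wavefront, that $L^2(X)$ is tempered, or that the complexification of $X$ is spherical, and the functions need not be $K$-finite. On the other hand we do not classify the discrete parts.

When $X$ is a group the Fourier image of the Schwartz space was found by Arthur \cite{Arthur}. For $K$-finite functions on symmetric spaces it is due to Carmona and Delorme \cite{CD,Del98} and to van den Ban and Schlichtkrull \cite{BS}. The shape of our statement comes from the $p$-adic theorem of Delorme, Harinck and Sakellaridis \cite{DHS}, which holds under additional hypotheses on $X$.

For general real spherical spaces, Delorme, Knop, Kr\"otz and Schlichtkrull constructed Bernstein maps on $L^2$ by spectral methods \cite{DKKS}, and Delorme proved a scattering theorem conditional on a conjecture about the discrete series \cite{Del23}. We shall take the geometry and the location of the spectrum from \cite{KK,KKOS,DKKS}. The rest of the $L^2$ theory will be proved in the form that we need, in Sections~\ref{sec-bernstein} and~\ref{sec-scattering}.

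The real difficulty lies with the adjoints $B_J^*$. A wave equation gives the continuity of $B_J$ quite quickly. But the continuity of $B_J^*$ says that waves leave compact sets faster than any power of the time, with polynomial control in the frequency and the $K$-type, even at thresholds. Unitarity of scattering does not imply this. For $\SL(2,\R)$ it can be read from the formula for the $c$-function, and in general there is no such formula.

Our substitute is the flow of a one-parameter subgroup of $G$ on a compactification of $X$. In Section~\ref{sec-flow} we estimate functionals that are invariant under the subgroup contracted by the flow, one critical level at a time. The estimate is exact apart from a polynomial denominator, which does not depend on the Schwartz seminorm and so can be removed at the end. This is a quantitative form of Bruhat's method, extended to the boundary. The comparison of rates at a fixed point is adapted from Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS}, and the induction resembles the analysis of resonances of gradient flows \cite{DR}. In Section~\ref{sec-intertwiners} we use the standard intertwining integrals of $G$ to recover a function from those functionals.

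\section{Spherical spaces at infinity}
\label{sec-geometry}

Boldface letters will denote varieties over $\R$, and plain letters their real points. Let $\mathbf G$ be a connected reductive group, $K\subseteq G$ a maximal compact subgroup, and $P=MAN_0$ a minimal parabolic subgroup. Extend $\fa$ to a Cartan subalgebra of $\fg_\C$, let $\ft\supseteq\fa$ be the real span of its cocharacters, and let $W$ be its Weyl group. Highest weights, and $\rho$, refer to a Borel subgroup contained in $\mathbf P_\C$.

We identify $\fg$ with its dual using the trace form of a faithful representation, which is Euclidean and rational on $\ft$. The center $\Cen(\fg)$ of $\U(\fg)$ is the algebra of $W$-invariant polynomials in $\Lambda\in\ft_\C$. Real and imaginary parts are taken relative to $\ft$.

Let $\bX=\mathbf G/\mathbf H$. We assume throughout that $P$ has an open orbit in $X$ and that $X$ has a $G$-invariant measure. Then some power of the canonical bundle of $\bX$ has a nonzero invariant section.

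The following facts are from \cite[Section 7]{KK}; see also \cite[Sections 2 and 3]{DKKS}. There is a parabolic subgroup $\mathbf Q_0=\mathbf L_0\mathbf U\supseteq\mathbf P$ whose open orbit is $\mathbf U\times\mathbf L_0/\mathbf L_H$, where $\mathbf L_H$ contains the noncompact simple factors of $\mathbf L_0$. The Lie algebra $\fa_X$ of the torus $\mathbf A_X=\mathbf A/\mathbf A\cap\mathbf L_H$ will be identified with the orthogonal complement of $\fa\cap\fl_H$ in $\fa$. It is then central in $\fl_0$ and orthogonal to $\fl_H$.

Fix a smooth, quasi-projective fan whose support is the compression cone in $\fa_X$, and let $\mathbf T$ be its toric variety. There is a smooth $\mathbf G$-variety $\widehat\bX\supseteq\bX$, with compact set of real points, that is covered by the translates of an open subset
\begin{equation}\label{eq-lst}
\mathbf U\times\bigl(\mathbf L_0/\mathbf L_H\times_{\mathbf A_X}\mathbf T\bigr).
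\end{equation}
Its boundary is a normal crossings divisor, whose components $\mathbf D_i$ correspond to the primitive generators $e_i$ of the rays of the fan. By a \emph{cone} we shall mean a set $I$ of indices for which the $e_i$ span a cone $C_I$ of the fan. We write $\fa_I$ for their linear span. The cones index the $\mathbf G$-orbits in $\widehat\bX$.

We note two consequences of \eqref{eq-lst}. First, $\fg$ spans the logarithmic tangent bundle of $\widehat\bX$. Second, every finite subset of $\widehat\bX$ can be translated into the quasi-projective variety \eqref{eq-lst}, and so lies in an affine open set. Hence $\widehat\bX$ is quasi-projective \cite{Benoist}, and embeds equivariantly in a projective space \cite{Sumihiro}.

\begin{definition}
The \emph{boundary degeneration} $\bX_I$ is the open orbit in the normal bundle of the orbit indexed by $I$. The group $A_I=\{a_Z:Z\in\fa_I\}$ acts on $X_I$, with $a_{te_i}$ multiplying the $i$th normal coordinate by $e^{-t}$.
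\end{definition}

The open $\mathbf Q_0$-orbit of $\bX_I$ is again $\mathbf U\times\mathbf L_0/\mathbf L_H$, and on the slice $L_0/L_H$ the transformation $a_Z$ agrees with $\exp(Z)\in G$. The leading term of the invariant pluricanonical form is an invariant form on $\bX_I$. So $X_I$ satisfies the same assumptions as $X$.

We shall always let $G\times A_I$ act on \emph{half-densities}, and we write $\partial_Z$ for the generator of $a_{tZ}$.

\begin{lemma}\label{lem-relation}
Each $\bX_I$ is quasi-affine. If $Z\in\fa_I$, then on $X_I$
\[
\prod_{Z'\in WZ}\bigl(\partial_Z-\Lambda(Z')\bigr)=0,
\]
the product being expanded as a polynomial in $\partial_Z$ with coefficients in $\Cen(\fg)$.
\end{lemma}

\begin{proof}
The group $\mathbf L_H$ is reductive, so the open $\mathbf Q_0$-orbit is affine. Evaluating the invariant form on vector fields from $\mathfrak q_0$ gives regular functions on $\bX_I$ whose nonvanishing sets are affine and cover that orbit. Their translates cover $\bX_I$, which is therefore quasi-affine. So it suffices to check the identity on regular functions, multiplied by the square root of the invariant measure $\omega$.

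A highest weight function $\phi$ of weight $\mu$ is $\mathbf U$-invariant, so $a_Z\phi=e^{\mu(Z)}\phi$. Writing $\omega$ on $U\times L_0/L_H$, we find that $a_Z\omega=e^{2\rho(Z)}\omega$. Thus $\partial_Z=(\mu+\rho)(Z)$ on the module generated by $\phi\,\omega^{1/2}$, whose infinitesimal character is $\mu+\rho$.
\end{proof}

Cutting $\widehat X$ open along the divisors produces a compact manifold with corners, with interior $X$ and with a closed face $F_I$ for each cone. Choose boundary defining functions $x_i\le1$ and put $r_i=-\log x_i$. They identify $X_I$ with $F_I^\circ\times\R^I$. So $r=(r_i)$ is defined on every $X_I$, and $a_Z$ translates it by the coordinate vector $(Z_i)$ of $Z=\sum_{i\in I} Z_ie_i$.

Borrowing Melrose's term, we call an operator on $X_I$ a \emph{$b$-operator} if it lies in the algebra generated by $\fg$ and $C^\infty(F_I)$. Since $\fg$ spans the logarithmic tangent bundle, these are locally the polynomials in $\partial/\partial y_k$ and $\partial/\partial r_j$ whose coefficients are smooth functions of coordinates $(y_k,x_j)$ on $F_I$. If $I\subseteq J$, then setting $x_j=0$ for $j\in J\setminus I$ in the coefficients gives the \emph{normal operator} on $X_J$. This process respects products and adjoints, and sends each $u\in\U(\fg)$ to itself.

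\section{Harish-Chandra spaces}
\label{sec-spaces}

\begin{definition}
Put $\langle r\rangle=(1+|r|^2)^{1/2}$. For $k\geq0$ and $n\in\Z$ put
\[
\|f\|_{k,n}=\sum_u\|\langle r\rangle^n uf\|_{L^2(X_I)},
\]
where $u$ runs over a basis of the elements of $\U(\fg)$ of order at most $k$. The \emph{Harish-Chandra Schwartz space} $\HC(X_I)$ is the Fr\'echet space defined by all these norms. The norms with $n=0$ define the space $H^\infty(X_I)$ of smooth vectors.
\end{definition}

The function $\langle r\rangle$ is a radial function in the sense of Bernstein \cite{Bernstein}, so this is the usual definition. The compactly supported functions are dense in both spaces. On the weighted spaces the operators $a_{tZ}$ have norms that grow polynomially in $t$. For $k=0$ the same is true of $\exp(tY)$, where $Y\in\fg$.

Let $\Delta=1-\sum T_i^2$, for a basis $T_i$ of $\fg$ that is orthonormal for a $K$-invariant inner product. Then $\|\Delta^df\|$ is equivalent to $\|f\|_{2d,0}$. If $D$ is a $G$-invariant $b$-operator, then $D\Delta^{-d}$ is bounded for large $d$ and commutes with $\Delta^{-1}$. So every commuting family of such operators that is closed under adjoints has a joint spectral measure. In particular this is so for $\Lambda$ together with the variable $\nu\in\fa_I$ defined by $\partial_Z=i\langle\nu,Z\rangle$.

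\begin{theorem}[{\cite{KKOS,DKKS}}]\label{thm-gap}
There is a $W$-stable rational lattice $\mathcal L\subseteq\ft$ such that the spectrum of $\Cen(\fg)$ on each $L^2(X_I)$ lies in $\Sigma=\{\Lambda:\Re\Lambda\in\mathcal L\}/W$. \qed
\end{theorem}

Indeed \cite[Theorem 1.1]{KKOS} gives this for twisted discrete series. By the main theorem of \cite{DKKS}, the Plancherel measure is carried by the twisted discrete series of the boundary degenerations.

Use generators $z=(z_1,\dots,z_l)$ of $\Cen(\fg)$ to identify $\ft_\C/W$ with $\C^l$. For $R\ge1$ put
\[
\Omega_R=\{z:\operatorname{dist}(z,\Sigma)<R^{-1}(1+|z|)^{-b}\}.
\]
The roots of a monic polynomial are H\"older continuous functions of its coefficients, with polynomially growing constants. So we can fix $b$ so large that $\Re\Lambda$ is within $O(R^{-1/b})$ of $\mathcal L$ on $\Omega_R$. The next lemma uses Dixmier's method of functional calculus.

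\begin{lemma}\label{lem-multiplier}
Let $m(z,\nu)$ be a smooth function on $\Omega_R\times\fa_I$, each of whose derivatives is bounded by a polynomial in $R$, $|z|$ and $|\nu|$. For all $k,n\ge0$ there are $k'$ and $C$, depending on $m$ only through those polynomials, such that
\[
\|mf\|_{k,n}\le CR^C\|f\|_{k',n}.
\]
\end{lemma}

\begin{proof}
After multiplying by a cutoff equal to $1$ on $\Sigma$, we may suppose that $m$ is defined everywhere, with bounds of the same kind. Since $m$ commutes with $\U(\fg)$, we may take $k=0$.

Call a bounded operator $T$ \emph{smooth} if $s\mapsto e^{is\cdot r}Te^{-is\cdot r}$ is smooth in norm. The $C^n$-norm of this function bounds the iterated commutators of $T$ with $r$, and hence the norm of $T$ for $\|\ \|_{0,n}$. Conjugating $\Delta^d$ by $e^{is\cdot r}$ gives a polynomial family of isomorphisms from the Sobolev space of order $2d$ onto $L^2$. So $T_0=\Delta^{-1}$ is smooth, and for large $d$ so are the real coordinates $T_1,\dots,T_q$ of $\Delta^{-d}(z,\nu)$.

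These operators are self-adjoint and commute. By Duhamel's formula the $C^n$-norm of $e^{itT_i}$ is $O((1+|t|)^n)$. By Fourier inversion the $C^n$-norm of $\psi(T_0,\dots,T_q)$ is then bounded by some $C^{n'}$-norm of $\psi$ on a ball. Take $\psi(t_0,t)=t_0^{\,e}\,m(t/t_0^d)$ for $t_0>0$, and $\psi=0$ otherwise. If $e$ is large, then its $C^{n'}$-norm is bounded by a polynomial in $R$. Since $m=\psi(T_0,\dots,T_q)\Delta^e$, the lemma follows.
\end{proof}

\begin{example}\label{ex-M}
Let $\mathcal M$ be the algebra of functions $m(\lambda,\nu)$ on $\mathcal L/W\times\fa_I$ that are smooth in $\nu$, with each derivative polynomially bounded in $(\lambda,\nu)$. By the lemma, $m(\Re\Lambda,\nu)$ acts continuously on $\HC(X_I)$.
\end{example}

By a \emph{denominator} we shall mean a product of nonzero real linear forms in $\nu$.

\begin{lemma}\label{lem-division}
Let $d$ be a denominator. If $g\in H^\infty(X_I)$ and $d(\nu)g\in\HC(X_I)$, then $g\in\HC(X_I)$, and its seminorms are bounded by seminorms of $d(\nu)g$.
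\end{lemma}

\begin{proof}
It suffices to remove one factor $\partial_Z$. On almost every line in the direction $Z$, each derivative $ug$ tends to zero at both ends. Recover it by integrating $\partial_Zug$ over the half-line on which $\langle r\rangle$ increases. This gives $\|g\|_{k,n}\le C\|\partial_Zg\|_{k,n+2}$.
\end{proof}

\section{Bernstein maps}
\label{sec-bernstein}

Let $I\subseteq J$ be cones, and put $\delta=\min_{j\in J\setminus I}r_j$. A collar for $F_J$ in $F_I$ identifies the regions of $X_J$ and $X_I$ where $\delta$ is large. We choose it to preserve the $r_j$ for $j\in J$; it changes the other $r_j$ by bounded amounts. Denote by
\[
\iota\colon L^2(X_J)\longrightarrow L^2(X_I)
\]
multiplication by a cutoff $\prod_{j\in J\setminus I}\chi(r_j)$, equal to $1$ where $\delta$ is large, followed by this identification. If $D$ is a $b$-operator on $X_I$ with normal operator $D_J$, then by Taylor's formula
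\begin{equation}\label{eq-commutator}
\|(D\iota-\iota D_J)f\|_{k,n}\le C\sum_u\bigl\|\langle r\rangle^n\min(1,e^{-\delta})\,uf\bigr\|
\end{equation}
for finitely many $u\in\U(\fg)$.

Two identifications that induce the same map of normal bundles differ by a diffeomorphism which, when conjugated by $a_Z$, tends to the identity on compact sets as the $Z_j$, $j\in J\setminus I$, tend to $+\infty$. So their effects on $a_Zf$ differ by $o(1)$ in $L^2$. In particular $\|(g\iota-\iota g)a_Zf\|\to0$ for $g\in G$.

\begin{theorem}\label{thm-bernstein}
There is a unique bounded $G$-map $B=B_{IJ}\colon L^2(X_J)\to L^2(X_I)$ such that for all $f$
\begin{equation}\label{eq-asymptotic}
\|(B-\iota)a_Zf\|\longrightarrow0\qquad\text{as }Z_j\to+\infty\text{ for all }j\in J\setminus I .
\end{equation}
It has the following properties.
\begin{enumerate}[\rm (a)]
\item It maps $\HC(X_J)$ continuously into $\HC(X_I)$.
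\item There are $k$, $C$ and $\epsilon>0$ such that $\|(B-\iota)f\|\le Ce^{-\epsilon R}\|f\|_{k,0}$ whenever $f\in H^\infty(X_J)$ is supported where $\delta\ge R$.
\item It commutes with $A_I$, and $DB=BD_J$ for every $G$-invariant $b$-operator $D$.
\item $B_{IJ}B_{JJ'}=B_{IJ'}$.
\end{enumerate}
\end{theorem}

We write $B_J=B_{\emptyset J}$. Put $Y=\sum_{j\in J\setminus I}e_j$ and
\begin{equation}\label{eq-p}
p(s)=\prod_{Y'\in WY}\bigl(s-\Lambda(Y')\bigr),
\end{equation}
and let $d$ be the degree of $p$. By Lemma~\ref{lem-relation}, $a_{tY}f$ solves the equation $p(d/dt)=0$ on $X_J$. We shall construct $B$ as a wave operator for this equation, by Cook's method. The splitting of the roots follows Harish-Chandra's theory of the constant term, as in \cite{DKS}. The averaging in the next lemma goes back to Bernstein \cite[Section 11]{SV}.

\begin{lemma}\label{lem-averaging}
Let $v\colon\R\to H^\infty(X_I)$ be a smooth solution of $p(d/dt)v=0$ with $\|v(t)\|$ polynomially bounded. Then $\|v(0)\|^2\le d\limsup_{t\to+\infty}\|v(t)\|^2$.
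\end{lemma}

\begin{proof}
Realize $\Cen(\fg)$ by multiplication operators on a measure space. At almost every point $v(t)$ is an exponential polynomial with at most $d$ exponents. These are imaginary, because $\int(1+|t|)^{-n}\|v(t)\|^2dt$ is finite for some $n$. The mean of $|v(t)|^2$ over $t>0$ at that point is infinite unless the coefficients are constants $c_i$, and then it is $\sum|c_i|^2\ge|v(0)|^2/d$. Now apply Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-bernstein}]
Let $\Gamma$ be the companion matrix of $p$. Over $\Sigma$ the real parts of its eigenvalues lie in $2\epsilon\Z$ for some $\epsilon>0$. Let $\Pi_0$, $\Pi_+$ and $\Pi_-$ be the spectral projections for which they are zero, positive and negative. Lemma~\ref{lem-multiplier}, with $R$ a power of $2+|t|$, applies to
\[
e^{t\Gamma}\Pi_0\quad(t\in\R)\qquad\text{and}\qquad e^{\epsilon t}e^{\mp t\Gamma}\Pi_\pm\quad(t\ge0).
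\]
Indeed these functions are holomorphic on $\Omega_R$. They are bounded there by Cauchy's formula, on the boundary of a union of discs of radius comparable to $(1+|t|)^{-1}$ about the relevant eigenvalues. Cauchy's estimates then bound their derivatives.

For $f\in\HC(X_J)$ let $V(t)$ be the column with entries $\iota\partial_Y^ia_{tY}f$, for $0\le i<d$. Then $V'=\Gamma V+E$, where the only nonzero entry of $E$ is a sum of commutators as in \eqref{eq-commutator}. In $\HC(X_I)$, both $V$ and $E$ are polynomially bounded in $t$, and $E$ decreases rapidly as $t\to+\infty$. Define $Bf$ to be the first entry of
\[
\lim_{t\to+\infty}e^{-t\Gamma}\Pi_0V(t)=\Pi_0V(0)+\int_0^\infty e^{-s\Gamma}\Pi_0E(s)\,ds .
\]
This map satisfies (a). It commutes with $A_I$, and by \eqref{eq-commutator} also with $\Cen(\fg)$.

Solve for $\Pi_+V$ from $+\infty$ and for $\Pi_-V$ from $-\infty$. We find that $(B-\iota)a_{tY}f$ is the first entry of
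\[
\int_t^\infty e^{(t-s)\Gamma}(\Pi_0+\Pi_+)E(s)\,ds-\int_{-\infty}^te^{(t-s)\Gamma}\Pi_-E(s)\,ds .
\]
So it tends to zero in $\HC(X_I)$ as $t\to+\infty$. If $f$ is supported where $\delta\ge R$, then $\|E(s)\|_{k,0}\le C\min(1,e^{-R-s})\|f\|_{k',0}$, and we obtain (b) for Schwartz functions, with a smaller $\epsilon$.

Lemma~\ref{lem-averaging}, applied to $Ba_{tY}f$, shows that $\|B\|^2\le d$. Applied to $(gB-Bg)a_{tY}f$ and to $(DB-BD_J)a_{tY}f$, it gives equivariance and (c). Applied to the difference of two candidates for $B$, it gives uniqueness. By density (b) holds in general, and it implies \eqref{eq-asymptotic}. Finally, by (b) the map $B_{IJ}B_{JJ'}$ satisfies \eqref{eq-asymptotic} for compactly supported $f$, and this proves (d).
\end{proof}

Suppose that $J=I\cup\{j\}$ and $f\in H^\infty(X_I)$. Apply (b) to a cutoff of $f$, transported to $X_J$, and pair the result with $f$. For large $R$ we obtain
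\begin{equation}\label{eq-tail}
\|1_{r_j>R+1}f\|^2\le\|f\|\,\|1_{r_j>R}B_{IJ}^*f\|+Ce^{-\epsilon R}\|f\|\,\|f\|_{k,0}.
\end{equation}
If $I\cup\{j\}$ is not a cone, then $r_j$ is bounded on $X_I$.

\section{Scattering operators}
\label{sec-scattering}

The Fourier transform for $A_I$ gives a decomposition $L^2(X_I)=\int^\oplus L^2(X_I,\nu)\,d\nu$. Each fiber is the space of square-integrable half-densities on $F_I^\circ$, and $\Delta$ acts on it as an elliptic operator. We defer the proof of the following result to Section~\ref{sec-flow}.

\begin{theorem}\label{thm-imaginary}
The infinitesimal character of an irreducible subrepresentation of $L^2(X_I,\nu)$ satisfies $\Im\Lambda\in W\nu$.
\end{theorem}

\begin{definition}
Denote by $L^2(X_I)_\disc$ the intersection of the kernels of the operators $B_{IJ}^*$ with $J\supsetneq I$, and by $P_I$ the orthogonal projection onto it.
\end{definition}

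\begin{lemma}\label{lem-discrete}
The spaces $B_{IJ}L^2(X_J)_\disc$, for $J\supseteq I$, span a dense subspace of $L^2(X_I)$. For almost every $\nu$, the fiber of $L^2(X_I)_\disc$ is the closed span of all the irreducible subrepresentations of $L^2(X_I,\nu)$.
\end{lemma}

\begin{proof}
The first statement follows from transitivity, by descending induction on $I$.

By \eqref{eq-tail}, the norm of $1_{r_j>R}P_I1_{\Delta\le c}$ tends to zero as $R\to\infty$, for every $c$ and every $j\notin I$. So by Rellich's lemma $P_I1_{\Delta\le c}$ has finite rank in almost every fiber. Its range there is stable under $K$ and $\Cen(\fg)$, and so by Harish-Chandra's admissibility theorem it generates a finite sum of irreducible representations. Thus almost every fiber of $L^2(X_I)_\disc$ is a discrete sum.

By Theorem~\ref{thm-imaginary} we now have $|\Im\Lambda|=|\nu|$ on each $L^2(X_J)_\disc$. If $J\supsetneq I$, then almost every $\nu\in\fa_J$ is longer than its projection to $\fa_I$. Hence $|\Im\Lambda|>|\nu|$ on the orthogonal complement of $L^2(X_I)_\disc$. By Theorem~\ref{thm-imaginary} again, almost no fiber of that complement has an irreducible subrepresentation.
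\end{proof}

Let $\fc\subseteq\ft$ be the span of the highest weights of $\C[\bX]$. It contains $\fa_X$. We shall use two properties of Knop's \emph{little Weyl group} $W_X$ of $\bX_\C$, which is a finite reflection group acting on $\fc$.

\begin{theorem}[{\cite{Knop1,Knop2}}]\label{thm-knop}
The invariant valuations of $\C(\bX)$ that are trivial on Borel-invariant functions are the rational points of a closed Weyl chamber $\mathcal V\subseteq\fc$ for $W_X$. For every $W_X$-invariant polynomial $q$ on $\fc_\C$ there is an invariant differential operator on $\bX$ that acts on the isotypical part of $\C[\bX]$ of highest weight $\mu$ by $q(\gamma)$, where $\gamma$ is the projection of $\mu+\rho$ to $\fc$. These operators include those from $\Cen(\fg)$. \qed
\end{theorem}

By \eqref{eq-lst}, a Borel eigenfunction of weight $\mu$ vanishes to order $\mu(e_i)$ along $\mathbf D_i$. So every $C_I$ lies in $\mathcal V$.

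\begin{lemma}\label{lem-momentum}
On each $L^2(X_I)$ there is a $\mathcal V$-valued self-adjoint operator $\xi$ that commutes with $G\times A_I$. These operators are intertwined by the Bernstein maps. On $L^2(X_I)_\disc$ the operator $\xi$ is the $W_X$-conjugate of $\nu$ that lies in $\mathcal V$.
\end{lemma}

\begin{proof}
Let $D$ be one of Knop's operators. It preserves every submodule of $\C[\bX]$, so it does not increase the order of a pole along $\mathbf D_i$. The leading terms of regular functions along $\mathbf D_i$ form an algebra that generates the function field of $\bX_{\{i\}}$, so no nonzero differential operator annihilates them all. Hence $D$ is logarithmic along $\mathbf D_i$, since otherwise its most singular part would do so. Its normal operator acts on the leading terms by the same scalars as $D$. So $D$ is a $b$-operator. Iterating, and repeating the proof of Lemma~\ref{lem-relation}, we find that on $X_I$
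\[
\prod_{w\in W_X}\bigl(\partial_Z-\langle w\gamma,Z\rangle\bigr)=0\qquad(Z\in\fa_I).
\]

The formal adjoint of $D$ is invariant, so it preserves the isotypical parts of $\C[\bX]$ and commutes with all of Knop's operators. Therefore $\gamma\in\fc_\C/W_X$ has a spectral measure on each $L^2(X_I)$, and by Theorem~\ref{thm-bernstein}(c) the Bernstein maps intertwine these measures. Let $\xi$ be the conjugate of $\Im\gamma$ in $\mathcal V$.

At each point of the joint spectrum, the displayed identity shows that some representative $\gamma$ restricts to $i\nu$ on $\fa_I$. On the discrete part $|\Im\gamma|=|\Im\Lambda|=|\nu|$, and so $\Im\gamma=\nu$.
\end{proof}

The reflection hyperplanes of $W_X$ that do not contain $\fa_J$ divide it into chambers. A \emph{channel} is a pair $(J,c)$, where $c$ is one of these chambers. Let $\mathcal H_{J,c}$ be the part of $L^2(X_J)_\disc$ where $\nu\in c$. On it $\xi=w_c\nu$, for an isometric embedding $w_c\colon\fa_J\to\fc$ induced by $W_X$. So if $v\in\fc$, then
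\[
U_t=e^{it\langle\xi,v\rangle}\quad\text{acts on $\mathcal H_{J,c}$ as}\quad a_{tv_c},\qquad\text{where } v_c=w_c^*v\in\fa_J .
\]
Take $v$ outside a finite union of hyperplanes, so that $(v_c)_j\neq0$ for all $j\in J$, and distinct channels have distinct coordinate vectors $v_c$. Call $(J,c)$ \emph{outgoing for $I$} if $J\supseteq I$ and $(v_c)_j>0$ for all $j\in J\setminus I$. The following is an analogue of asymptotic completeness in many-body scattering.

\begin{proposition}\label{prop-complete}
The Bernstein maps give a unitary isomorphism onto $L^2(X_I)$ from the direct sum of the $\mathcal H_{J,c}$ over the channels that are outgoing for $I$.
\end{proposition}

\begin{proof}
If $g$ belongs to an outgoing channel, then by \eqref{eq-asymptotic}
\begin{equation}\label{eq-free}
U_tB_{IJ}g=\iota\,a_{tv_c}g+o(1)\qquad(t\to+\infty).
\end{equation}
The norm of the right-hand side tends to $\|g\|$, and its mass concentrates where $r/t$ is near $v_c$. So our map is an isometry.

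We prove surjectivity by descending induction on $I$. Let $f$ be orthogonal to the range. We may suppose that $f$ lies in a bounded spectral subspace for $\Delta$. Let $I'=I\cup\{j\}$ be a larger cone, and expand $B_{II'}^*f$ in the channels that are outgoing for $I'$. By transitivity, only channels with $(v_c)_j<0$ occur. So by \eqref{eq-free} the mass of $U_tB^*_{II'}f$ in the region $r_j>0$ tends to zero, and \eqref{eq-tail} gives
\[
\limsup_{t\to+\infty}\|1_{r_j>R+1}U_tf\|^2=O(e^{-\epsilon R}).
\]

Next, $f$ is orthogonal to $L^2(X_I)_\disc$, and so lies in the closed span of the images of the channels with $J\supsetneq I$. For those channels $v_c\notin\fa_I$. Hence the joint spectral measure of $\nu\in\fa_I$ and $\langle\xi,v\rangle$ at $f$ is absolutely continuous. By the Riemann--Lebesgue lemma $U_tf\to0$ weakly in almost every fiber. By Rellich's lemma and dominated convergence, the mass of $U_tf$ over each compact subset of $F_I^\circ$ tends to zero. The two estimates together give $f=0$.
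\end{proof}

Let $\beta_{IJ}$ be the probability that a standard Gaussian vector in $\fa_J$ has positive $j$th coordinate for all $j\in J\setminus I$. Averaging the proposition over Gaussian $v$ gives
\begin{equation}\label{eq-resolution}
1=P_I+\sum_{J\supsetneq I}\beta_{IJ}\,B_{IJ}P_JB_{IJ}^*\qquad\text{on }L^2(X_I).
\end{equation}

Denote by $W(J,J')$ the set of isomorphisms $\fa_J\to\fa_{J'}$ induced by elements of $W_X$.

\begin{proposition}\label{prop-scattering}
For $w\in W(J,J')$ there is a unique unitary $G$-map $S_w\colon L^2(X_J)_\disc\to L^2(X_{J'})_\disc$ such that $S_wa_Z=a_{wZ}S_w$ and $B_{J'}S_w=B_J$. On $L^2(X_J)_\disc$ one has
\begin{equation}\label{eq-BB}
P_{J'}B_{J'}^*B_J=\sum_{w\in W(J,J')}S_w .
\end{equation}
\end{proposition}

\begin{proof}
Call $\mathfrak b=w_c\fa_J$ the \emph{type} of the channel $(J,c)$. The set $w_cc$ is the interior of $\mathfrak b\cap\mathcal V$ in $\mathfrak b$. So the channels of this type are the $(J',wc)$ with $w\in W(J,J')$, each listed once. Channels of different types have orthogonal images in $L^2(X)$, because the spectral measures of $\xi$ on them are mutually singular.

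If $(J,c)$ is outgoing for $\emptyset$, then $v_c$ lies in the interior of $C_J\subseteq\mathcal V$ and is $W_X$-conjugate to the projection of $v$ to $\mathfrak b$. This determines $v_c$ and $J$. So for a given $v$ at most one channel of each type is outgoing. But every channel is outgoing for some $v$. By Proposition~\ref{prop-complete}, all the channels of one type are therefore mapped unitarily onto the same subspace of $L^2(X)$.

On $\mathcal H_{J,c}$ define $S_w$ to be $B_J$ followed by the inverse of the restriction of $B_{J'}$ to $\mathcal H_{J',wc}$. This is the only possible definition. It intertwines $\xi$, and so carries $a_Z$ to $a_{wZ}$. Formula \eqref{eq-BB} follows from the list of the channels of type $\mathfrak b$.
\end{proof}

\section{The Paley--Wiener theorem}
\label{sec-pw}

Put $\HC(X_J)_\disc=\HC(X_J)\cap L^2(X_J)_\disc$ and $c(J)=\sum_{J'}|W(J,J')|$.

\begin{theorem}[Paley--Wiener Theorem]\label{thm-main}
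Let $X$ be a unimodular real spherical variety.
\begin{enumerate}[\rm (a)]
\item The operators $B_{IJ}$, $B_{IJ}^*$ and $P_J$ restrict to continuous maps between Harish-Chandra Schwartz spaces.
\item Each $S_w$ restricts to a topological isomorphism $\HC(X_J)_\disc\to\HC(X_{J'})_\disc$.
\item The map $f\mapsto(P_JB_J^*f)_J$ is a topological isomorphism from $\HC(X)$ onto the space of families $(g_J)\in\bigoplus_J\HC(X_J)_\disc$ such that $S_wg_J=g_{J'}$ for all $w\in W(J,J')$. Its inverse is the wave packet map
\[
(g_J)\longmapsto\sum_Jc(J)^{-1}B_Jg_J .
\]
\end{enumerate}
\end{theorem}

Here is the analytic result on which this depends. Its proof occupies the last two sections.

\begin{theorem}\label{thm-key}
Let $I\subsetneq J$, and suppose that $P_J$ acts continuously on $\HC(X_J)$. Then $P_JB_{IJ}^*$ maps $\HC(X_I)$ continuously into $\HC(X_J)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
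By \eqref{eq-resolution}, Theorem~\ref{thm-bernstein}(a) and Theorem~\ref{thm-key}, a descending induction shows that every $P_I$ acts continuously on $\HC(X_I)$. By \eqref{eq-resolution} for $X_J$ and transitivity,
\[
B_{IJ}^*=\sum_{J'\supseteq J}\beta_{JJ'}B_{JJ'}P_{J'}B_{IJ'}^* .
\]
This proves (a).

Choose $Z\in\fa_J$ so that the vectors $wZ$, for $w\in W(J,J')$, are distinct. The operation $T\mapsto\partial_{w'Z}T-T\partial_Z$ preserves continuity on Schwartz spaces, and multiplies $S_w$ by $\partial_{w'Z-wZ}$. Apply it to \eqref{eq-BB} once for each $w'\ne w$. We find that a denominator times $S_w$ is continuous, and Lemma~\ref{lem-division} gives (b).

The transform in (c) takes values in the invariant families because $B_{J'}S_w=B_J$. It is injective by \eqref{eq-resolution}. If $(g_J)$ is invariant, then by \eqref{eq-BB} the $J'$-component of the transform of its wave packet is $\sum_Jc(J)^{-1}|W(J,J')|\,g_{J'}=g_{J'}$.
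\end{proof}

\begin{remark}
In the language of \cite{CH}, the $\mathsf{SF}$-module $\HC(X)$ is a direct summand of $\bigoplus_J\HC(X_J)_\disc$. So for every Fr\'echet representation $V$, admissible or not, a morphism $\HC(X)\to V$ is the same thing as a family of morphisms $T_J\colon\HC(X_J)_\disc\to V$ with $T_{J'}S_w=T_J$.
\end{remark}

\begin{remark}
The space $X$ is a finite union of $G$-orbits. The manifold with corners, the spaces $X_J$ and the Bernstein maps all split accordingly. So the theorem holds for each orbit $G/H$ separately.
\end{remark}

\section{Flows and coinvariants}
\label{sec-flow}

This section uses nothing from Sections~\ref{sec-bernstein}--\ref{sec-pw} except notation. Fix a cone $I$ and a nonzero $Y\in\fa$. Let $L$ be the centralizer of $Y$, let $\fn$ be the sum of the \emph{negative} eigenspaces of $\ad Y$, and put
\[
Q=LN,\qquad \varrho=-\tfrac12\operatorname{tr}(\ad Y|_\fn).
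\]
Identify $\Cen(\fl)$ with the $W_L$-invariant polynomials in $\Lambda$. We use the usual shift, so that each element of $\Cen(\fg)$ is congruent modulo $\fn\U(\fg)$ to the element of $\Cen(\fl)$ given by the same polynomial. Thus $\Lambda(Y)=Y+\varrho$.

\begin{definition}
An element of $\Cen(\fl)$ is \emph{transverse} if it is a product of factors $\Lambda(\eta)-c$ with $\eta\in\ft$, $\langle\eta,Y\rangle\ne0$ and $c\in\R$. When $Y$ is rational we require $\eta$ and $c$ to be rational too.
\end{definition}

Consider a fixed point of the flow $\exp(tY)$ on $F_I$. Choose local parameters on $\widehat\bX$ there that are eigenfunctions for the split torus generated by $Y$, and that include equations for the boundary divisors. We obtain a \emph{chart}, with analytic coordinates $y_k$ and $r_j=-\log x_j$ on $X_I$, in which the flow is
\[
y_k\longmapsto e^{\mu_kt}y_k,\qquad r\longmapsto r+tZ .
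\]
The new $r_j$ differ from the old ones by smooth functions on $F_I$. The set $E=I\cup\{j:Z_j\ne0\}$ is a cone, $Z$ belongs to $\fa_E$, and the same coordinates serve on $X_E$.

Within the chart we write $a_{tZ}$ for translation of $r$ alone, and $\partial_Z$ for its generator. Put $\partial_k=\partial/\partial y_k$ and $\kappa=\frac12\sum|\mu_k|$. As an operator on half-densities,
\begin{equation}\label{eq-Y}
Y=\partial_Z-\kappa-\sum_{\mu_k<0}\mu_k\,\partial_k\circ y_k-\sum_{\mu_k>0}\mu_k\,y_k\partial_k .
\end{equation}

Choose a point $x\in X_E$ in the chart with $y_k=0$ whenever $\mu_k\ne0$, so that $\exp(tY)x=a_{tZ}x$. Its stabilizer $\fh\subseteq\fg$ is a sum of eigenspaces $\fh_c$ of $\ad Y$. The orbit $\mathbf C=\mathbf Lx$ has tangent space $\fl/\fh_0$, so near $x$ it is the locus defined by those equations $y_k=0$.

\begin{lemma}\label{lem-dichotomy}
At least one of the following holds.
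\begin{enumerate}[\rm (i)]
\item For every $\mathbf L$-equivariant algebraic vector bundle on $\mathbf C$, some transverse element of $\Cen(\fl)$ acts as zero on local sections.
\item $\kappa\ge\varrho$, and if $\kappa=\varrho$, then $|Z|\le|Y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\C$, and regard covectors as elements of $\fg$ by means of moment maps. Thus $T^*_x\bX_E=\fh^\perp$ and $T^*_x\mathbf C=\fh^\perp\cap\fl$.

Suppose that $\det(\ad\zeta|_\fn)$ vanishes for all $\zeta\in\fh^\perp\cap\fl$, and so on all of $T^*\mathbf C$. Evaluate it on the logarithmic differential of a highest weight function on $\mathbf C$. We find that the weight $\mu$ of that function is orthogonal to some root $\alpha$ of $\fn$. Since $\mathbf C$ is quasi-affine, our bundle is a quotient of $V\otimes\mathcal O_{\mathbf C}$ for a finite-dimensional $\mathbf L$-module $V$. Each highest weight of $V\otimes\C[\mathbf C]$ is such a $\mu$ plus a weight of $V$. So $\prod_\alpha\prod_c(\Lambda(\alpha^\vee)-c)$ annihilates $V\otimes\C[\mathbf C]$, where $\alpha$ runs over the roots of $\fn$ and $c$ over a suitable finite set of rationals. It is therefore the zero differential operator, and (i) holds.

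Otherwise choose $\zeta\in\fh^\perp\cap\fl$ with $\ad\zeta$ invertible on $\fn$. For $c>0$ the form $\langle\zeta,[\cdot,\cdot]\rangle$ pairs $\fg_c$ perfectly with $\fg_{-c}$, and vanishes on $\fh_c\times\fh_{-c}$. The nonzero $\mu_k$ are the nonzero eigenvalues of $Y$ on $\fg/\fh$, and so
\[
\kappa-\varrho=\tfrac12\sum_{c>0}c\,(\dim\fg_c-\dim\fh_c-\dim\fh_{-c})\ge0 .
\]

Suppose that equality holds. Then $[\fh_c,\zeta]=(\fh^\perp)_c$ for all $c\ne0$, by a count of dimensions. So the translates of $\fh^\perp\cap\fl$ under the stabilizer of $x$ are dense in $\fh^\perp$, and its $\mathbf G$-translates are dense in $T^*\bX_E$.

For a covector $\zeta'$, let $s(\zeta')$ be its value on the vector field of $a_{tZ}$, and let $\zeta'_\ft\in\ft_\C$ be conjugate to its semisimple part. The function
\[
\zeta'\longmapsto\prod_{Y'\in WY}\bigl(s(\zeta')-\langle\zeta'_\ft,Y'\rangle\bigr)
\]
is regular and invariant. It vanishes on $\fh^\perp\cap\fl$, where $s(\zeta')=\langle\zeta',Y\rangle$, so it vanishes identically. At the base point of the slice $\mathbf L_0/\mathbf L_H$ there is a covector, conormal to the $\mathbf U$-orbit, that lies in $Z+\mathfrak u$. For it $s(\zeta')=|Z|^2$ and $\zeta'_\ft=Z$. So $|Z|^2=\langle Z,Y'\rangle$ for some $Y'\in WY$, and $|Z|\le|Y|$.
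\end{proof}

The last step is in the spirit of Knop's study of moment maps \cite{Knop1}. Call a chart \emph{escaping} if $|Z|\le|Y|$ and $Z_j\ge0$ for all $j\notin I$. We allow $Z\in\fa_I$.

Now let $\mathcal T$ be a Hilbert space with a one-parameter unitary group $U_t$. Let $\Psi\colon\HC(X_I)\to\mathcal T$ be a continuous linear map such that
\begin{equation}\label{eq-Psi}
\Psi(\fn\,\HC(X_I))=0\qquad\text{and}\qquad\Psi(\exp(tY)f)=e^{-t\varrho}U_t\Psi(f).
\end{equation}
Let $|\ |\colon\mathcal T\to[0,\infty]$ be a lower semicontinuous seminorm, possibly infinite, such that $|U_tv|\le C(1+|t|)^C|v|$. We shall say that a map into $\mathcal T$ is \emph{controlled} if its composition with $|\ |$ is bounded by a continuous seminorm on $\HC(X_I)$.

\begin{proposition}\label{prop-flow}
There is a transverse $D\in\Cen(\fl)$, depending only on $X$, $I$ and $Y$, such that $\Psi\circ D$ is controlled whenever the following condition holds.
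\begin{enumerate}[\rm (E)]
\item For each escaping chart there is a continuous seminorm $q$ on $\HC(X_I)$ with this property: if $f$ is supported in the chart and $U_{-t}\Psi(a_{tZ}f)$ converges in $\mathcal T$ as $t\to+\infty$, then its limit $v$ satisfies $|v|\le q(f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We shall repeatedly replace $\Psi$ by $\Psi\circ D$ with $D$ transverse. This preserves \eqref{eq-Psi}. It preserves (E) too, because in an escaping chart $Da_{tZ}f$ differs from $a_{tZ}D_Ef$ by an exponentially small term, where $D_E$ is the normal operator.

\emph{Step 1: reduction to one chart.} An equivariant projective embedding gives a continuous function $h([v])=\langle Yv,v\rangle/\langle v,v\rangle$ on $F_I$ that increases strictly along nonconstant trajectories. Let $h_1<\dots<h_s$ be its values at the fixed points. Let $O_i$ be the open set of points whose trajectories eventually have $h>h_i$, so that $O_s=\emptyset$, and put $O_0=F_I$. We assume that $\Psi$ is controlled on the functions supported over each compact subset of $O_i$, and we shall obtain the same for $O_{i-1}$.

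In a chart, call the $y_k$ with $\mu_k>0$ and the $x_j$, $j\notin I$, with $Z_j<0$ the \emph{unstable coordinates}. About each fixed point at height $h_i$ choose a closed coordinate box, so thin in the other directions that $h>h_i$ where trajectories leave it. Every point of the box with a nonzero unstable coordinate then lies in $O_i$. Fix finitely many boxes whose interiors cover the fixed set at height $h_i$.

As $\epsilon\to0$ the compact sets $\{h\ge h_i-\epsilon\}\setminus O_i$ decrease to that fixed set. So each compact subset of $O_{i-1}$ flows in finite time into the union of $O_i$ and the interiors of the boxes. By \eqref{eq-Psi} and a partition of unity, it suffices to control $\Psi$ on the space $\mathcal S$ of Schwartz functions supported over one box.

Fix a cutoff $\chi$ in the unstable coordinates, supported in the box and equal to $1$ near $0$. We need only consider functions supported where $\chi=1$. Every term that involves a derivative of $\chi$ is already controlled.

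\emph{Step 2: weights.} Let $\mathcal D$ be the algebra of $b$-operators on the box. Say that $T\in\mathcal D$ has weight $w$ if $\exp(-tY)\,T\exp(tY)=e^{wt}T$. The elements of $\fl$ have weight zero, and the eigenvectors in $\fn$ have positive weights. Among the coordinates and their derivatives, those of positive weight are exactly the unstable coordinates and the \emph{stable derivatives} $\partial_k$, for which $\mu_k<0$.

Let $\phi$ range over the monomials in the unstable coordinates, and $\partial$ over the stable derivatives. Define right ideals
\[
\mathcal I_w=\sum_{\wt\phi>w}\phi\,\mathcal D+\sum_{\wt\phi=w}\phi\,\partial\,\mathcal D .
\]
Expanding in power series, with the stable derivatives written on the left, we see that every analytic operator of positive weight lies in $\mathcal I_0$. Likewise an analytic function of weight $w$ is a combination of monomials $\phi$ of weight at least $w$. Applying these remarks to commutators shows that $\fl\,\mathcal I_w\subseteq\mathcal I_w$, and that $\fl$ also preserves the first summand of $\mathcal I_w$.

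Each $T\in\fn$ is congruent to $\sum_{\mu_k<0}\partial_k\circ b_k(T)$ modulo multiples of unstable coordinates, where the $b_k(T)$ are functions. Since $\fg$ spans the logarithmic tangent space, the matrix $(b_k(T))$ has full rank at the fixed point, and we may assume that this is so on the box. So each stable derivative lies in $\fn\mathcal D+\sum_{\wt\phi>0}\phi\mathcal D$. Since $[T,\phi]$ has larger weight than $\phi$, we obtain
\begin{equation}\label{eq-ideal}
\mathcal I_w\subseteq\fn\,\mathcal D+\sum_{\wt\phi>w}\phi\,\mathcal D .
\end{equation}
From \eqref{eq-Y}, if $\phi$ has weight $w$, then
\begin{equation}\label{eq-graded}
(Y+\varrho)\,\phi\equiv\phi\,(\partial_Z-c_w)\pmod{\mathcal I_w},\qquad\text{where } c_w=\kappa-\varrho+w .
\end{equation}
We shall control the maps $g\mapsto\Psi(\phi g)$ on $\mathcal S$ by descending induction on $w=\wt\phi$.

\emph{Step 3: large weights.} Put
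\[
v(t)=e^{t\varrho}U_{-t}\Psi\bigl(\chi\exp(tY)(\phi g)\bigr)=e^{t(\varrho-w)}U_{-t}\Psi\bigl(\chi\phi\exp(tY)g\bigr),
\]
using the linear flow of the chart. By \eqref{eq-Psi}, $v'(t)$ involves only derivatives of $\chi$. Those terms are controlled by one fixed seminorm, and $\Psi$ is continuous for one fixed seminorm. In these seminorms the flow grows at some fixed exponential rate. So if $w$ is large enough, then $v(t)\to0$ in $\mathcal T$, and $v(0)=-\int_0^\infty v'(t)\,dt$ is controlled.

\emph{Step 4: the case $c_w>0$.} Suppose that all weights larger than $w$ have been treated. By \eqref{eq-ideal}, $\Psi\circ T$ is controlled for every $T\in\mathcal I_w$. Put
\[
v(t)=U_{-t}\Psi(\phi\chi\,a_{tZ}g).
\]
By \eqref{eq-graded}, $v'=c_wv+e$, where $|e(t)|$ is bounded by a polynomial in $t$ times a seminorm of $g$. Since $v$ grows at most polynomially in $\mathcal T$,
\[
v(0)=-\int_0^\infty e^{-c_wt}e(t)\,dt ,
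\]
and this is controlled. The same argument applies if $c_w=0$ and some $x_j$ is unstable, because then $\chi\,a_{tZ}g$ decreases rapidly in $\mathcal S$.

\emph{Step 5: the case where $c_w\le0$ and Lemma~\ref{lem-dichotomy}\textup{(i)} holds.} Let $\phi_a$ be the monomials of weight $w$. For $T\in\fl$, a count of weights shows that
\[
T\phi_a\equiv\sum_b\phi_b\,T_{ba}\pmod{\mathcal I_w},
\]
where the operators $T_{ba}$ involve only the coordinates of weight zero and derivatives along $\mathbf C$. Passing to this quotient amounts to taking the terms of weight $w$ in the unstable coordinates, and integrating over the stable $y_k$. So $(T_{ba})$ is the action of $T$ on the sections of an equivariant algebraic bundle over $\mathbf C$. This is the bundle of functions of weight $w$ on the unstable manifold, tensored with the determinant of the span of the stable derivatives. (The half-densities of $X_E$ are trivialized by its invariant measure.)

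By the lemma and analyticity, there is a transverse $D$ with $D\phi_a\in\mathcal I_w$ for all $a$. Replacing $\Psi$ by $\Psi\circ D$ completes this step.

\emph{Step 6: the remaining case.} Now $w=0$, $\kappa=\varrho$, and the chart is escaping. Put $V=\partial_Z-\Lambda(Y)$, which lies in $\mathcal I_0$ by \eqref{eq-graded}, and put
\[
q(V)=\prod_{Z'\in WZ,\ Z'\ne Y}\bigl(V+\Lambda(Y-Z')\bigr),
\]
expanded with coefficients in $\Cen(\fl)$ on the left. Since $|Z|\le|Y|$, we have $\langle Y-Z',Y\rangle>0$ in each factor. So $q(0)$ is transverse. Since $q(V)-q(0)\in\mathcal I_0$, it suffices to control $\Psi\circ q(V)$.

Let $T=\prod_{Z'\in WZ}(\partial_Z-\Lambda(Z'))$, with coefficients in $\Cen(\fg)$ on the left. Modulo $\fn\mathcal D$, the operator $q(V)V$ equals $T$ if $Y\in WZ$, and $TV$ otherwise. By Lemma~\ref{lem-relation} the normal operator of $T$ on $X_E$ is zero. So each term in the expansion of $T$ contains some $x_j$ with $Z_j>0$. But $T$ has weight zero, so each term also contains a factor of positive weight. Therefore
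\[
T\in\sum_{Z_j>0}\mathcal I_0\,x_j\,\mathcal D .
\]

Now put $v(t)=U_{-t}\Psi(q(V)a_{tZ}g)$. Its derivative is $U_{-t}\Psi(q(V)Va_{tZ}g)$. The $x_j$ above are exponentially small on the support of $a_{tZ}g$. So $v'(t)$ is exponentially small, both in $\mathcal T$ and for $|\ |$, in terms of a seminorm of $g$. Hence $v(t)$ converges, and $v(0)-v(\infty)$ is controlled. Finally $v(\infty)$ is controlled by (E), applied to the image of $g$ under the normal operator of $q(V)$.

Transverse elements were introduced only in Steps 5 and 6, for the finitely many boxes and the finitely many weights with $c_w\le0$. So their product does not depend on $\Psi$ or on $|\ |$.
\end{proof}

We shall apply the proposition twice, each time with the help of Vogan's reduction to real infinitesimal character.

\begin{theorem}[{\cite[Theorem 16.10]{Knapp}, \cite{ALTV}}]\label{thm-vogan}
For an irreducible unitary representation of $G$, the vector $\Im\Lambda$ is conjugate to some $\nu\in\fa$. The representation is induced, from any parabolic subgroup whose Levi factor is the centralizer of $\nu$, from $\sigma\otimes e^{i\nu}$, where $\sigma$ is irreducible and unitary with real infinitesimal character. \qed
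\end{theorem}

We realize $\Ind_Q^G$ on functions that transform under $Q$ on the left. Evaluation at $1\in G$ then annihilates the image of $\fn$, and carries the action of $\Cen(\fl)$ to the infinitesimal character of the inducing representation.

\begin{proof}[Proof of Theorem~\ref{thm-imaginary}]
By Lemma~\ref{lem-relation}, some representative $\Lambda$ restricts to $i\nu$ on $\fa_I$. So it suffices to prove that $|\Im\Lambda|\le|\nu|$. Suppose not, and let $Y\in\fa$ be conjugate to $\Im\Lambda$. The subrepresentation is $\pi=\Ind_Q^G(\sigma\otimes e^{iY})$.

Define $\Psi(f)$ by taking the Fourier coefficient of $f$ at $\nu$, projecting it to $\pi$, and evaluating at $1$. This is a nonzero map that satisfies \eqref{eq-Psi} with $U_t=e^{it|Y|^2}$.

Consider an escaping chart. If $Z\notin\fa_I$, then the Fourier coefficient of $a_{tZ}f$ tends weakly to zero in every Sobolev space, so $\Psi(a_{tZ}f)\to0$ weakly. If $Z\in\fa_I$, then
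\[
U_{-t}\Psi(a_{tZ}f)=e^{it(\langle\nu,Z\rangle-|Y|^2)}\Psi(f),
\]
and $\langle\nu,Z\rangle<|Y|^2$. In both cases the only possible limit is zero. So (E) holds for the seminorm that is infinite on all nonzero vectors, and we obtain $\Psi\circ D=0$. But $\Psi\circ D=D(\Lambda)\Psi$, and each factor of $D(\Lambda)$ has imaginary part $\langle\eta,Y\rangle\ne0$. This is a contradiction.
\end{proof}

\section{Intertwining integrals}
\label{sec-intertwiners}

It remains to prove Theorem~\ref{thm-key}. Choose a rational $Y$ in the interior of $C_J$ whose centralizer $L$ is the centralizer of $\fa_J$. We keep the notation $Q$, $\fn$ and $\varrho$ of the last section. By Lemma~\ref{lem-discrete} and Theorems~\ref{thm-imaginary} and~\ref{thm-vogan}, almost every fiber of $L^2(X_J)_\disc$ is a sum of representations
\begin{equation}\label{eq-constituent}
\Ind_Q^G(\sigma\otimes e^{i\nu}),\qquad\text{with }\Lambda=\lambda+i\nu\text{ and }\lambda\in\mathcal L .
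\end{equation}
We shall express evaluation at $1$ in these representations by an operator that respects the weights $\langle r\rangle^n$.

Let $\mathcal J$ be the standard intertwining operator from \eqref{eq-constituent} to the representation induced from the opposite parabolic subgroup $\overline Q=L\overline N$. It is defined by meromorphic continuation of an integral over $\overline N$. We shall use the following facts \cite{HC,KS}, \cite[Chapter 10]{Wallach}.

For generic $\nu$, the products $\mathcal J^*\mathcal J$ and $\mathcal J\mathcal J^*$ equal a scalar $\eta(\sigma,\nu)$. Embedding $\sigma$ in a principal series expresses $\eta^{-1}$ as a product of Plancherel factors of real rank one. By Harish-Chandra's formulas for those factors, with a suitable representative $\lambda$,
\begin{equation}\label{eq-eta}
\eta^{-1}=\text{constant}\cdot\prod_\alpha\Lambda(\alpha^\vee)\,\tan\bigl(\tfrac\pi2\Lambda(\alpha^\vee)\bigr)^{\epsilon_\alpha}.
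\end{equation}
Here $\alpha$ runs over the roots of $\ft$ in $\fn_\C$, each $\epsilon_\alpha$ is $0$ or $\pm1$, and the nonzero constant belongs to a fixed finite set.

Define $p$ by \eqref{eq-p}, for our present $Y$. The following construction is a form of Casselman's. We have $p(Y+\varrho)\in\fn\U(\fg)$. So if $T\in\U(\fn)$ is a monomial with $[Y,T]=-cT$, then
\[
p(Y+\varrho+c)\,T=T\,p(Y+\varrho)\in T\fn\U(\fg).
\]
Let $0=c_0<c_1<\dots<c_l$ be the values of $c$ that are at most $\varrho+1$. Let $\mathcal N$ be the right ideal of $\U(\fg)$ generated by the monomials with $c>\varrho+1$. Then
\begin{equation}\label{eq-casselman}
\prod_{i\ge0}p(Y+\varrho+c_i)\in\mathcal N\qquad\text{and}\qquad\prod_{i\ge1}p(Y+\varrho+c_i)\,\fn\subseteq\mathcal N .
\end{equation}

On $X_J$ we have $p(\partial_Y)=0$. So there is a polynomial $q$, with coefficients in $\Cen(\fg)[\partial_Y]$, such that
\[
(s-\partial_Y)\,q(s)=\prod_{i\ge0}p(s+c_i).
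\]
Fix $\psi\in C_c^\infty(N)$ with $L^2$-norm one, let it act by convolution, and define
\[
\mathcal Af=\lim_{t\to+\infty}e^{t\varrho}\,a_{-tY}\,\psi\,\exp(tY)\,q(Y+\varrho)f .
\]

\begin{lemma}\label{lem-A}
The limit exists for $f\in H^\infty(X_J)$, and there is an integer $k_0$ such that $\|\mathcal Af\|_{0,n}\le C_n\|f\|_{k_0,n}$ for every $n\in\Z$. Moreover $\mathcal A$ annihilates the image of $\fn$, commutes with $A_J$ and $P_J$, and satisfies
\[
\mathcal A\exp(tY)=e^{-t\varrho}a_{tY}\mathcal A .
\]
\end{lemma}

\begin{proof}
If $T$ is a monomial with $c>\varrho+1$, then
\[
e^{t\varrho}\,\psi\exp(tY)\,T=e^{t(\varrho-c)}(\psi T)\exp(tY).
\]
Here $\psi T$ is again convolution with a test function on $N$, so this operator is exponentially small for each norm $\|\ \|_{0,n}$. By the first formula in \eqref{eq-casselman}, the derivative of the expression defining $\mathcal Af$ is a sum of such operators applied to fixed derivatives of $f$. This gives the limit and the estimate. The second formula in \eqref{eq-casselman} shows that $\mathcal A$ annihilates the image of $\fn$. The rest is clear from the definition.
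\end{proof}

The formula for $\mathcal A$ involves only the action of $G\times A_J$, so $\mathcal A$ acts separately in each constituent of each fiber. In \eqref{eq-constituent} we have $\partial_Y=\Lambda(Y)$, and we write
\[
q_0=q(\Lambda(Y))=\prod_{(Y',i)\ne(Y,0)}\bigl(\Lambda(Y-Y')+c_i\bigr)\qquad(Y'\in WY).
\]

\begin{lemma}\label{lem-norm}
For generic $\nu$, and smooth vectors $f$ in \eqref{eq-constituent},
\[
\int_K\|\mathcal A\,kf\|^2\,dk=|q_0|^2\,\eta\,\|f\|^2,
\]
provided that the Haar measures are suitably normalized.
\end{lemma}

\begin{proof}
Replace $i\nu$ by a complex parameter $\zeta$, and consider
\[
\lim_{t\to+\infty}e^{t(\varrho-\zeta(Y))}\bigl\langle\exp(tY)\,q(Y+\varrho)f,\,f'\bigr\rangle
\]
for fixed smooth vectors in the compact picture. Where the integral defining $\mathcal Jf'$ converges absolutely, Langlands' lemma \cite[Section 5.3]{Wallach} identifies this limit with $q_0\langle f(1),(\mathcal Jf')(1)\rangle$.

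If the threshold $\varrho+1$ in the definition of $q$ is raised sufficiently, then the proof of Lemma~\ref{lem-A} shows that the limit exists and is holomorphic on any prescribed bounded set of parameters $\zeta$. So the identity for that larger $q$ continues to generic imaginary $\zeta$. There, raising the threshold multiplies both sides by the same nonzero number. So the identity also holds for the original $q$.

Take $f'=\psi^*f''$. We find that $\mathcal Af=q_0\,\mathcal J^*f_\psi$, where $f_\psi$ is the vector, induced from $\overline Q$, that is supported in $\overline QN$ and equal to $\psi(n^{-1})f(1)$ on $N$. Hence $\|\mathcal Af\|^2=|q_0|^2\eta\,\|f(1)\|^2$. Now integrate over $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-key}]
Write $\Phi=P_JB_{IJ}^*$. By Lemma~\ref{lem-A}, the map
\[
\Psi=\mathcal A\,\Phi\colon\HC(X_I)\longrightarrow L^2(X_J)
\]
satisfies \eqref{eq-Psi} with $U_t=a_{tY}$. We claim that it satisfies (E) for each of the seminorms $\|\ \|_{0,n}$.

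Let $f$ be supported in an escaping chart, and let $g\in C_c^\infty(X_J)$. Because $Y$ is interior to $C_J$, \eqref{eq-asymptotic} gives
\[
\langle a_{-tY}B_{IJ}^*a_{tZ}f,\,g\rangle=\langle a_{tZ}f,\,\iota\,a_{tY}g\rangle+o(1).
\]
The two functions on the right are concentrated near $r=tZ$ and $r=tY$. So their inner product tends to zero unless $E=J$ and $Z=Y$. In that case it tends to $\langle\tilde f,g\rangle$, where $\tilde f$ is $f$ regarded as a function on $X_J$ by means of the chart. The family $a_{-tY}B_{IJ}^*a_{tZ}f$ is bounded in $H^\infty(X_J)$, so the limit in (E) is either $0$ or $\mathcal AP_J\tilde f$. This is controlled, by Lemma~\ref{lem-A} and the hypothesis on $P_J$.

Proposition~\ref{prop-flow} now supplies a single transverse $D$ such that $\Psi\circ D$ is continuous for all the norms $\|\ \|_{0,n}$.

Let $\Theta$ be the operator on $L^2(X_J)_\disc$ that acts in \eqref{eq-constituent} by the scalar $D(\Lambda)\,|q_0|^2\eta$. By Lemma~\ref{lem-norm}, for smooth vectors $g'$ in the discrete part and all $g\in H^\infty(X_J)$,
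\begin{equation}\label{eq-Theta}
\langle\Theta g',g\rangle=\int_K\langle\mathcal A\,D\,kg',\,\mathcal A\,kg\rangle\,dk .
\end{equation}
Since $\Theta$ commutes with $G$, this shows that it is continuous on smooth vectors. Taking $g'=\Phi f$, we obtain for each $n$ a continuous seminorm $\|\ \|'$ on $\HC(X_I)$ such that
\[
|\langle\Theta\Phi f,g\rangle|\le\|f\|'\,\|g\|_{k_0,-2n}.
\]
Let $g$ run through cutoffs of $\langle r\rangle^{2n}\Theta\Phi f$. We find that
\[
\|\Theta\Phi f\|_{0,n}^2\le C\,\|f\|'\,\|\Theta\Phi f\|_{k_0,0}.
\]
By equivariance, $\Theta\Phi$ therefore maps $\HC(X_I)$ continuously into $\HC(X_J)$. The same argument, using only \eqref{eq-Theta} and Lemma~\ref{lem-A}, shows that $\Theta$ acts continuously on $\HC(X_J)_\disc$.

Finally we remove $\Theta$. Fix the class of $\lambda$ in $\mathcal L/W$. By \eqref{eq-eta}, the scalar by which $\Theta$ acts is one of a list of functions $\theta_1(\nu),\dots,\theta_m(\nu)$, where $m$ is independent of $\lambda$. Up to constants from a fixed finite set, each $\theta_i$ is a product of a bounded number of factors
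\[
\bigl(i\ell(\nu)+c\bigr)^{\pm1}\qquad\text{and}\qquad\tan\bigl(\tfrac\pi2(i\ell(\nu)+c)\bigr)^{\pm1}.
\]
The linear forms $\ell$ belong to a fixed finite set, and they are nonzero on $\fa_J$ because $\ell(Y)\ne0$. The numbers $c$ are $O(1+|\lambda|)$, and are rational with a common denominator. So each factor, when multiplied by $\ell(\nu)$, belongs to the algebra $\mathcal M$ of Example~\ref{ex-M}. Hence there is a denominator $d$ with $d/\theta_i\in\mathcal M$ for all $i$.

On the discrete part we have $\prod_i\bigl(d-(d/\theta_i)\Theta\bigr)=0$. Expanding the product gives $d^m=\Theta'\Theta$, where $\Theta'$ is a polynomial in $\Theta$ with coefficients in $\mathcal M$. So $d^m\Phi=\Theta'\,\Theta\Phi$ is a continuous map from $\HC(X_I)$ into $\HC(X_J)$. By Lemma~\ref{lem-division}, so is $\Phi$.
\end{proof}

\end{document}
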